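\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\pc}{p_{\rm c}}
\newcommand{\xc}{x_{\rm c}}
\newcommand{\Phic}{\Phi_{\rm c}}
\newcommand{\pho}{\phi_{\rm or}}
\newcommand{\Trel}{T_{\rm rel}}

\begin{document}

\title{Mode-coupling exponents of facilitated spin mixtures: a proof for the ${\mathsf F}_{12}$ scenario}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Facilitated spin mixtures on the Bethe lattice are believed to realize the ${\mathsf F}_{12}$ scenario of mode-coupling theory (MCT). This belief rests on simulations and on a cavity calculation in which a class of blocking histories is assumed to be negligible. We prove the critical laws without that assumption. At distance $\epsilon$ from the discontinuous transition, the persistence obeys the critical decay $t^{-a}$ and the von Schweidler law up to constant factors. The two relaxation times are of order $\epsilon^{-1/2a}$ and $\epsilon^{-\gamma}$, with exponents given by the Gamma-function relations of MCT. Near the continuous transition the persistence decays as $t^{-2a}$ up to times of order $\epsilon^{-1/a}$, and at the tricritical point it is asymptotic to an explicit multiple of $1/\ln^4t$. For uniform facilitation we also determine the spectral gap up to a constant factor, for both kinds of transition.
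\end{abstract}

\maketitle

\section{Introduction}

Few theories of the glass transition make predictions as sharp as those of mode-coupling theory (MCT). A single number $\lambda$ fixes the approach to the plateau of the correlations, the departure from it, and the divergence of the relaxation times~\cite{Gotze}. These predictions come from an uncontrolled closure of the equations of motion. It is therefore natural to ask whether a system with local interactions can be shown to obey them.

The facilitated spin models of Fredrickson and Andersen~\cite{FA} are good candidates. On a Bethe lattice they arrest at a bootstrap percolation threshold~\cite{CLR,SBT}, and mixing spins of different facilitation produces a discontinuous and a continuous transition line, as in the ${\mathsf F}_{12}$ schematic model~\cite{SDCA}. Arenzon and Sellitto~\cite{AS} simulated these mixtures and found the fitted exponents compatible with MCT along both lines. Further numerical tests appeared in Ref.~\cite{Sellitto}. Gamma-function relations of the MCT type had also been found for the sizes of minimal rearrangements on Bethe lattices~\cite{MS}.

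The main analytical advance is due to Perrupato and Rizzo~\cite{PR}. They classified the histories of a blocked spin by the number of times its set of blocking neighbors switches. Keeping those with at most one switch, they obtained the MCT scaling equation and an explicit $\lambda$. The other histories were discarded on numerical evidence. The recent extension to subleading terms and to the tricritical point~\cite{PMR} relies on the same hypothesis and identifies the obstacle: if a neighbor that has just relaxed could easily become stuck again, the discarded terms would be as large as the retained ones.

Much less has been proved (see Ref.~\cite{HT} for a review). For uniform facilitation, Martinelli and Toninelli~\cite{MT} showed that the spectral gap is positive in the whole liquid phase. For the oriented model with a continuous transition, Cancrini {\it et al.}~\cite{CMRT} placed the inverse gap between $\epsilon^{-2}$ and an unspecified power of $1/\epsilon$, where $\epsilon$ is the distance from the transition. For the discontinuous transition we know of no polynomial upper bound.

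Here we prove that the exponents predicted in Ref.~\cite{PR} are exact and that, for uniform facilitation, they also govern the spectral gap. The discarded histories have positive weight, so dropping them gives a lower bound on the persistence. For the upper bound we pass to a slower, oriented dynamics, in which we can show that they are negligible. Section~II recalls the MCT predictions and Sec.~III defines the model. The results are stated in Sec.~IV, derived in Sec.~V and discussed in Sec.~VI. The estimate of the discarded histories and the calculation of the gap are in the appendices.

\section{Mode-coupling theory: the scaling equation}

Near a transition line, MCT describes the distance $g(t)$ of the correlator from its critical plateau by $\sigma+\lambda g^2=\frac{d}{dt}\int_0^tg(s)g(t-s)\,ds$, where the term $\sigma$ vanishes on the line~\cite{Gotze}. We introduce the symmetric bilinear form
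\begin{equation}
S[G,H](t)=-\int_0^t[G(t-s)-G(t)]\,H'(s)\,ds=\iint_{s,s'<t<s+s'}G'(s)H'(s')\,ds\,ds'
\label{S}
\end{equation}
and write $S[G]=S[G,G]$. The MCT equation then reads $(1-\lambda)g^2=\sigma+S[g]$.

We shall use two properties of $S$. The first is {\em monotonicity}. If $G$ and $H$ are nonincreasing and $G(s)-G(t)\le H(s)-H(t)$ for all $s\le t$, then $S[G]\le S[H,G]\le S[H]$ at time $t$. The second is its value on powers,
\begin{equation}
S[s^{-x}](t)=\left[1-\frac{\Gamma^2(1-x)}{\Gamma(1-2x)}\right]t^{-2x},\qquad x<1 .
\label{power}
\end{equation}
For $1/2\le\lambda<1$ the MCT exponents $0<a<1/2$, $0<b\le1$ and $\gamma$ are defined by
\begin{equation}
\lambda=\frac{\Gamma^2(1-a)}{\Gamma(1-2a)}=\frac{\Gamma^2(1+b)}{\Gamma(1+2b)},\qquad \gamma=\frac1{2a}+\frac1{2b}.
\label{ab}
\end{equation}
Since $s^{-x}-1\ge1-s^x$, monotonicity gives $b\ge a$. Where the two lines of the ${\mathsf F}_{12}$ model meet, $\lambda=1$ and the predicted decay is logarithmic~\cite{GS}.

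\section{Facilitated spin mixtures and bootstrap percolation}

We work on the infinite tree with coordination $z=k+1\ge3$. Each site has a facilitation $f\in\{2,\dots,k\}$, drawn independently from a fixed distribution, and we put $m=z-f$. Each site also has a Poisson clock of rate one. A ring is {\em legal} if at least $f$ neighbors are down. At a legal ring the spin is redrawn, and it is set up with probability $p$. This is the Metropolis dynamics of Ref.~\cite{AS} in a different time unit. Initially the spins are independent and up with probability $p$, so the process is stationary and reversible. All probabilities include the average over facilitations. The persistence $\phi(t)$ is the probability that a given spin does not flip before time $t$.

Let $B_{n,j}(x)=\sum_{i\ge j}\binom ni x^i(1-x)^{n-i}$, and let $\langle\cdot\rangle$ be the average over $m$. Define
\begin{align}
F(x)&=\langle B_{k,m}(x)\rangle,\qquad
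K(x)=k(k-1)\Big\langle\binom{k-2}{m-1}x^{m-1}(1-x)^{k-1-m}\Big\rangle,\\
\Phi(x)&=p\langle B_{z,m+1}(x)\rangle+(1-p)\langle B_{z,m+1}(\tilde x)\rangle,\qquad \tilde x=p\langle B_{k,m+1}(x)\rangle .
\end{align}
The bootstrap percolation equation is $x=pF(x)$, and $\Phi(x)$ is the corresponding fraction of frozen spins~\cite{AS}. The threshold is given by $1/\pc=\max_{[0,1]}F(x)/x$. We suppose that the maximum is attained at a single point $\xc$. Since $F(1)=1$ and $F'(1)=0$, we have $\xc<\pc<1$ and $\pc F'(\xc)=1$. The critical plateau $\Phic$ is the value of $\Phi(\xc)$ at $p=\pc$.

We call the transition {\em discontinuous} if $\xc>0$ and $F''(\xc)<0$. It is {\em continuous} if $\xc=0$ and $F''(0)<0$, and {\em tricritical} if $\xc=0$, $F''(0)=0$ and $F'''(0)<0$. In the first two cases we set, following Ref.~\cite{PR},
\begin{equation}
\lambda=1+\frac{F''(\xc)}{2K(\xc)} .
\label{lambda}
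\end{equation}
Differentiating $F$ gives $F''\ge-K$, so that $1/2\le\lambda<1$. Uniform facilitation $f=k$ gives a continuous transition with $\lambda=1/2$. Uniform facilitation $f<k$ gives a discontinuous one, because then $F'(0)=0$ and $F$ has a single inflection point.

The mixture of Ref.~\cite{AS} has $z=4$, a fraction $q$ of spins with $f=3$, and the rest with $f=2$. Then $F(x)=3qx+3(1-2q)x^2+(3q-2)x^3$. The transition is discontinuous for $q<1/2$, tricritical at $q=1/2$ and continuous for $q>1/2$, with
\begin{equation}
\lambda=\frac{4-9q+6q^2}{6-16q+12q^2}\quad(q<1/2),\qquad \lambda=\frac1{2q}\quad(q>1/2).
\end{equation}
The simulations of Ref.~\cite{AS} also contain a fraction $r=10^{-3}$ of spins with $f=z$. We take $r=0$, because two adjacent up spins of that kind block each other forever and leave no strictly liquid phase.

\section{Critical dynamics: exact results}

Let $\epsilon=\pc-p\ge0$ be small enough, and let $a$, $b$, $\gamma$ be given by Eqs.~(\ref{ab}) and (\ref{lambda}). The letters $c$ and $C$ denote positive constants that may change from line to line and do not depend on $t$ or $\epsilon$. We write $X\asymp Y$ for $cY\le X\le CY$. At $\epsilon=0$ the time $\tau$ below is infinite. Statements about integrals and gaps refer to $\epsilon>0$.

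{\em Discontinuous transition.} With $\tau=\epsilon^{-\gamma}$,
\begin{equation}
c\,t^{-a}-C(t/\tau)^b\le\phi(t)-\Phic\le C\,t^{-a}-c\,(t/\tau)^b\quad(1\le t\le\tau),\qquad \int_0^\infty\phi\,dt\asymp\tau .
\label{resD}
\end{equation}
Thus the plateau is crossed at a time $\tau_\beta\asymp\epsilon^{-1/2a}$. The critical decay holds well before $\tau_\beta$, and the von Schweidler law well after it.

{\em Continuous transition.} With $\tau=\epsilon^{-1/a}$,
\begin{equation}
\phi(t)\asymp t^{-2a}\quad(1\le t\le c\tau),\qquad \int_0^\infty\phi\,dt\asymp\epsilon^2\tau .
\label{resC}
\end{equation}

{\em Tricritical point.} At $p=\pc$,
\begin{equation}
\lim_{t\to\infty}\phi(t)\ln^4t=\frac z2A_*^2,\qquad A_*=\frac{4\pi^2K(0)}{|F'''(0)|}.
\label{resT}
\end{equation}
For $z=4$ and $q=1/2$ the limit is $32\pi^4$.

{\em Spectral gap.} For every uniform facilitation $2\le f\le k$, the inverse spectral gap of the dynamics on the infinite tree satisfies
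\begin{equation}
\Trel\asymp\tau .
\label{resG}
\end{equation}
For $f=k$ the exponent is $1/a\simeq2.530$, whatever $k$. For $z=4$ and $f=2$ it is $\gamma\simeq2.187$.

\section{Derivation of the critical laws}

\subsection{Cavity inequalities}

Consider a branch whose root has its parent pinned up. Let $\psi(t)$ be the probability that the root stays up until time $t$. As long as it does, its $k$ sub-branches evolve as independent copies of the same process.

We also use the {\em oriented} dynamics of the branch, in which a ring is legal when fewer than $m$ children are up. Let $\chi(t)$ be the probability that, in this dynamics, the root starts up and has no legal ring before $t$.

The functions $\phi$, $\psi$ and $\chi$ are survival probabilities of killed reversible processes. They are therefore mixtures of exponentials, and in particular they are nonincreasing and convex.

{\em Lower bound.} For every $\eta>0$,
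\begin{equation}
\psi(t)\ge pF(\psi(t))+p\,[K(\psi(t))-2k^3\eta]\;S\big[\min\{\psi,\psi(t)+\eta\}\big](t).
\label{lower}
\end{equation}
The first term counts the histories in which at least $m$ children stay up throughout. The second is the one-switch term of Ref.~\cite{PR}, truncated to avoid double counting.

To derive it, let $s_0\ge0$ be the first time at which $\psi\le\psi(t)+\eta$. For an ordered pair $(i,j)$ of distinct children, require that the initial up period of $i$ and the final up period of $j$ have lengths in $(s_0,t)$ with sum larger than $t$. By stationarity, this has the probability given by the factor $S$ in Eq.~(\ref{lower}). Require also that exactly $m-1$ other children stay up throughout, and that none of the rest has an initial or final up period longer than $s_0$. This has probability at least $K/[k(k-1)]-2k\eta$. Together these conditions block the root until time $t$. The events for different pairs are disjoint: each determines the set $\{i,j\}$, and $(i,j)$ excludes $(j,i)$ because the two periods of one child have total length at most $t$. This proves Eq.~(\ref{lower}). The same argument proves it with $\chi$ in place of $\psi$.

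{\em Upper bound.} Put $\nu=2/3$, $\kappa=1/100$ and
\begin{equation}
h(t)=\max\Big\{t^{-\nu},\ \sup_{s\le t}\,(s/t)^{\nu}[\chi(s)-\chi(t)]\Big\}.
\label{h}
\end{equation}
Convexity gives $\chi(s)-\chi(t)\le Ch[(t/s)^\nu-1]$, and hence $S[\chi]\le Ch^2$. The central estimate of this paper is
\begin{equation}
\chi(t)\le pF(\chi(t))+pK(\chi(t))\,S[\chi](t)+Ch(t)^{2+\kappa}.
\label{upper}
\end{equation}
It is proved in Appendix~\ref{appA} under the condition
\begin{equation}
p^{4/3}F'(\chi(t))\le\theta,\qquad \theta=\pc^{1/4}<1 .
\label{cond}
\end{equation}
This condition holds whenever $\chi(t)$ is close to $\xc$ or to $0$.

The appendix also gives a rough bound that needs no condition. For every integer $N\ge1$ and $t\ge2N$,
\begin{equation}
\chi(t)\le pF(\chi(t))+4kN[\chi(t/4N)-\chi(t)]+e^{-cN}.
\label{rough}
\end{equation}
Take $N$ large and fixed. While $\chi-pF(\chi)$ is bounded away from zero, each multiplication of $t$ by $4N$ lowers $\chi$ by a fixed amount. So for any $\eta>0$, $\chi$ falls below $\xc+\eta$ in a time bounded uniformly in $\epsilon$. If $\xc>0$, it also passes from $\xc-\eta$ to $\eta$ within a bounded factor of time.

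{\em Return to the persistence.} Keeping only the histories without switches gives
\begin{equation}
\phi(t)\ge\Phi(\psi(t)).
\label{philow}
\end{equation}
For the converse we compare Dirichlet forms, as in Ref.~\cite{MT}. Pin the central spin at its initial value and orient the lattice away from it. Every other site follows the oriented rule, except that the neighbors of a down center use $m+1$ in place of $m$. Let $\pho(t)$ be the probability that the center has no legal ring before $t$. Appendix~\ref{appA} shows that, under condition~(\ref{cond}),
\begin{equation}
\pho(t)\le\Phi(\chi(t))+Ch(t)^2 .
\label{phior}
\end{equation}

Given the central spin and the facilitations, $\phi$ and $\pho$ both have the form $(1,e^{-tH}1)$. Here $(\cdot,\cdot)$ is the equilibrium scalar product, and $H$ is minus the generator of the other spins plus the killing rate. Orienting only removes transitions, and a legal ring flips the center with probability at least $c_0=\min(p,1-p)$. Hence $H\ge c_0H_{\rm or}$ as quadratic forms, and the resolvents are ordered in the opposite way. Using also Jensen's inequality for the convex function $\phi$, we obtain
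\begin{equation}
\phi(t)\le\int_0^\infty\! e^{-\xi}\phi(\xi t)\,d\xi\le\int_0^\infty\! e^{-\xi}\pho(c_0\xi t)\,d\xi,\qquad
\int_0^\infty\!\phi\,dt\le\frac1{c_0}\int_0^\infty\!\pho\,dt .
\label{compare}
\end{equation}

\subsection{Comparison with trial functions}

Let $G$ be continuous, piecewise smooth and nonincreasing. Put
\begin{equation}
Z=pF(G)+pK(G)S[G]-G,\qquad h_G(t)=\sup_{s\le t}\,s|G'(s)|(s/t)^\nu .
\end{equation}
Then $G(s)-G(t)\le\frac32h_G[(t/s)^\nu-1]$ and $S[G]\le Ch_G^2$. Suppose that $|G-\xc|$ and $h_G$ are at most $\eta_0$ on an interval $[t_0,t_2]$, where $\eta_0$ is a small fixed constant. The following two rules hold for a large enough constant $C$.

(U) If $\chi<G$ on $(0,t_0]$ and $Z<-C(h_G+t^{-\nu})^{2+\kappa}$ on $[t_0,t_2]$, then $\chi<G$ on $(0,t_2]$.

(L) If $t_0=\eta_0$ and $Z>Ch_G^{2+\kappa}$ on $[t_0,t_2]$, then $\psi>G$ and $\chi>G$ on $[t_0,t_2]$.

To prove (U), let $t$ be the first time at which $\chi=G$. There $S[\chi]\le S[G]$ by monotonicity, and $h\le\frac32h_G+t^{-\nu}$. This contradicts Eq.~(\ref{upper}).

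To prove (L), note that $\psi\ge pe^{-\eta_0}>\xc+\eta_0+\eta_0^{1/3}$ on $(0,t_0]$. At the first time $t>t_0$ with $\psi=G$, use Eq.~(\ref{lower}) with $\eta=h_G^{1/3}$. The bracket in that equation is positive, since $K(\xc)>0$. The truncation of $\psi$ at level $G(t)+\eta$ dominates that of $G$. Truncating $G$ affects only times below some $s_0\le Ch_Gt$, and it lowers $S[G]$ by at most
\begin{equation}
2\int_0^{s_0}[G(t-s)-G(t)]\,|G'(s)|\,ds\le Ch_G^2(s_0/t)^{1/3}\le Ch_G^{7/3}.
\end{equation}
Hence $Z\le Ch_G^{7/3}$, a contradiction. The proof for $\chi$ is identical.

\subsection{Critical decay and von Schweidler law}

Our trial functions are power laws whose exponents are slightly shifted near three times $t_0<t_1<t_2$. Let $\delta=a\kappa/2$ and
\begin{equation}
\omega(t)=\delta\sum_{i=0}^2\min(t/t_i,t_i/t)^\delta,\qquad \Omega(t)=\exp\int_0^t\omega(s)\frac{ds}s\in[1,e^6].
\end{equation}
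For a small amplitude $\eta$ we take
\begin{equation}
G=\xc+U-V,\qquad U=\eta\,(t_0/t)^a\,\Omega^{\pm1},\qquad V=\eta\,(t/t_2)^b\,\Omega^{\mp1}.
\end{equation}
The upper signs serve for (U) and the lower signs for (L). Since $\omega\le3\delta$, $U$ decreases, $V$ increases, and $h_G\le C(U+V)\le C\eta$ on $[t_0,t_2]$. Up to Eq.~(\ref{suff}), constants do not depend on $\eta$ or on the $t_i$.

Fix $t$ and let $U_0(s)=U(t)(t/s)^a$. By Eq.~(\ref{power}), $S[U_0](t)=(1-\lambda)U(t)^2$. The function $\pm(U_0-U)$ is nonnegative on $(0,t)$. It is at least $c\,\omega(t)U(t)$ on $(t/4,t/2)$, because $\Omega(t)/\Omega(t/2)\ge1+c\,\omega(t)$. Inserting this in $S[U_0]-S[U]=S[U_0-U,U_0+U]$, and treating $V$ in the same way, gives
\begin{equation}
\pm\{(1-\lambda)U^2-S[U]\}\ge c\,\omega U^2,\qquad \pm\{(1-\lambda)V^2-S[V]\}\ge c\,\omega V^2 .
\label{gain}
\end{equation}
Expanding about $\xc$ and using Eq.~(\ref{lambda}), we find
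\begin{equation}
Z=\pc K(\xc)\big\{S[U-V]-(1-\lambda)(U-V)^2\big\}-\tilde\epsilon+O\big((U+V)^3\big),
\end{equation}
where $\tilde\epsilon=\epsilon\,[F(G)+K(G)S[G]]$. The cross term in the braces is $2S[U,-V]+2(1-\lambda)UV\asymp UV$, because $0\le S[U,-V]\le CUV$.

On $[t_0,t_2]$ our choice of $\delta$ gives $(U+V)^{2+\kappa}\le C\eta^\kappa\omega(U^2+V^2)$. We fix $\eta$ so small that Eq.~(\ref{gain}) absorbs all such errors. The conditions on $Z$ then follow from
\begin{equation}
{\rm(U)}\quad CUV<c\,\omega(U^2+V^2)+\tilde\epsilon,\qquad\qquad
{\rm(L)}\quad\tilde\epsilon<c\,\omega(U^2+V^2)+c\,UV .
\label{suff}
\end{equation}
For (L) we take $t_0=\eta_0$. For (U) we use Eq.~(\ref{rough}) to find $t_*\ge1$, independent of $\epsilon$, with $\chi(t_*)\le\xc+\eta/2$, and we take $t_0=t_*(2/\eta)^{1/a}$. Then $t^{-\nu}\le U$ for $t\ge t_0$, and $\chi<G$ on $(0,t_0]$ once $t_2$ is large.

At $\epsilon=0$ we take $t_1=t_2=\infty$. Then $V=\tilde\epsilon=0$ and both conditions hold.

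Near a discontinuous transition $\tilde\epsilon\asymp\epsilon$. Define $t_1$ and $t_2$ by $\eta(t_0/t_1)^a=\sqrt\epsilon$ and $\eta(t_1/t_2)^b=\Theta\sqrt\epsilon$, with a constant $\Theta$ to be chosen. Then $t_2\asymp\epsilon^{-\gamma}$. In terms of $y=t/t_1$,
\begin{equation}
U\asymp\sqrt\epsilon\,y^{-a},\qquad V\asymp\Theta\sqrt\epsilon\,y^b,\qquad \omega\ge\delta\min(y,1/y)^\delta,
\end{equation}
with constants independent of $\Theta$.

For (U), write $CUV\le c\,\omega V^2+C'U^2/\omega$. The last term is $O(\epsilon y^{\delta-2a})$ for $y\ge1$, so the condition holds beyond some large $y_0$. For $y\le y_0$ we have $UV\le C\Theta\epsilon y_0^{b-a}$, and it suffices to take $\Theta$ small. For (L), we have $\omega U^2\ge c\epsilon y^{\delta-2a}$ for $y\le1$, so the condition holds below some small $y_0$. For $y\ge y_0$ we have $UV\ge c\Theta\epsilon y_0^{b-a}$, and it suffices to take $\Theta$ large. Therefore
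\begin{equation}
\min\{\psi(t),\chi(t)\}-\xc\ge ct^{-a}-C(t/\tau)^b\quad(t\ge1),\qquad
\chi(t)-\xc\le Ct^{-a}-c\min(t/\tau,1)^b\quad(t>0).
\label{cavity}
\end{equation}
Beyond $t_2$ the first bound is trivial and the second follows because $\chi$ decreases.

Equation~(\ref{cavity}) gives $h\le C[t^{-a}+(t/\tau)^b]$ for $t\ge1$. The bracket is at least $c\sqrt\epsilon$, and $\Phi'(\xc)>0$. So the $O(\epsilon)$ variation of $\Phi$ with $p$ is negligible, and Eq.~(\ref{philow}) gives the lower bound in Eq.~(\ref{resD}). For $C\le t\le c\tau$ the term $h^2$ in Eq.~(\ref{phior}) is negligible too. Thus $\pho-\Phic$ obeys the upper bound of Eq.~(\ref{cavity}) in that range, and hence for all $t$, since $\pho$ is bounded and decreasing. Equation~(\ref{compare}) then gives the upper bound in Eq.~(\ref{resD}).

Near a continuous transition we take $t_2=\infty$, so that $V=0$ and $\tilde\epsilon\asymp\epsilon U$. We define $t_1$ by $\eta(t_0/t_1)^a=\epsilon$. Condition (U) always holds. Condition (L) holds for small $y=t/t_1$, where $\omega U\ge c\epsilon y^{\delta-a}$, and we apply the rule on that range. Hence $\chi(t)\le Ct^{-a}$ for all $t$, and $\psi(t)\ge ct^{-a}$ for $1\le t\le c\tau$. Now $\Phi(x)\asymp x^2$ and $2a<1$, so Eqs.~(\ref{philow})--(\ref{compare}) give the decay law in Eq.~(\ref{resC}). They also give $\pho(t)\le Ct^{-2a}$ for all $t$.

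\subsection{Integrated relaxation times}

The lower bounds on $\int\phi\,dt$ follow from the decay laws. For the upper bounds we need the tail. Let $\epsilon'=1$ in the discontinuous case and $\epsilon'=\epsilon$ in the continuous case, so that $x-pF(x)\ge c\epsilon'x$ for small $x$. Put
\begin{equation}
\bar h(t)=t^{-\nu}\max\{1,\sup_{s\le t}s^\nu\chi(s)\}\ \ge\ \max\{h(t),\chi(t)\}.
\end{equation}
When $\bar h$ is small, Eq.~(\ref{upper}) gives $\chi\le C\bar h^2/\epsilon'$.

There is a time $t_3\asymp\tau$ after which $\bar h/\epsilon'$ stays below any prescribed constant. In the continuous case this follows from $\chi\le Ct^{-a}$. In the discontinuous case it follows from Eq.~(\ref{cavity}) and the remarks after Eq.~(\ref{rough}). So $\chi\le\bar h/2$ for $t\ge t_3$, which means that $t^\nu\bar h(t)$ is constant there. Since $\Phi(x)=O(x^2)$,
\begin{equation}
\pho(t)\le C\bar h(t)^2\le C\epsilon'^2(\tau/t)^{4/3},\qquad t\ge t_3 .
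\end{equation}
This tail is integrable, and Eq.~(\ref{compare}) completes the proof of Eqs.~(\ref{resD}) and (\ref{resC}). In the discontinuous case we have also shown that $\int_0^\infty\chi\,dt\le C\tau$.

\subsection{Logarithmic relaxation}

At the tricritical point let $L=\ln(t/t_*)$. Take $G=A/L^2$ for $L\ge\sqrt A$, and $G=1$ at earlier times. As $L\to\infty$ with $s/t$ fixed, the ratio $s|G'(s)|/(t|G'(t)|)$ tends to one. It is bounded by $[1+\ln(t/s)/\sqrt A]^3$. So $h_G=O(L^{-3})$, and dominated convergence in Eq.~(\ref{S}) gives $S[G]\sim(2A/L^3)^2\,\pi^2/6$. Consequently
\begin{equation}
Z=\frac{\pc|F'''(0)|\,A^2}{6L^6}\,[A_*-A+o(1)].
\end{equation}
For $A\ne A_*$ this dominates the error terms in the two rules when $L$ exceeds some $L_0$. Put $t_0=t_*e^{L_0}$. If $A>A_*$, choose $t_*\ge1$ so large that $\chi(t_*)<A/L_0^2$, and apply (U). If $A<A_*$, choose $t_*$ so that $t_0=\eta_0$, and apply (L). We obtain $\chi\sim A_*/\ln^2t$ and $\liminf\psi\ln^2t\ge A_*$.

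Splitting the supremum in Eq.~(\ref{h}) at $s=t/\ln^6t$ shows that $h=o(\ln^{-2}t)$. Moreover $\pc F'(0)=1$ gives $\Phi(x)\sim zx^2/2$. Equations~(\ref{philow})--(\ref{compare}) now give Eq.~(\ref{resT}), since the average over $\xi$ does not change a logarithmic asymptote.

\section{Discussion and conclusions}

We have shown that facilitated spin mixtures on the Bethe lattice have exactly the exponents given by the MCT relations, along both transition lines, and that the decay becomes logarithmic where the lines meet. The mechanism is visible in the oriented dynamics. One long blocking period passes from a child to its parent with total weight one at criticality. For two separate periods to pass along the same path, each spin must be drawn up once more, which costs a factor $p$ per generation. Distinct long periods therefore originate in distinct branches, and these are independent.

The results also bear on the interpretation of simulations. For $q=0.2$ the asymptotic exponents are $a\simeq0.31$ and $\gamma\simeq2.5$, whereas the fits of Ref.~\cite{AS} gave $0.25$ and $2.81$. On the continuous line the persistence decays with exponent $2a$, as predicted in Ref.~\cite{PR}, and its integral diverges as $\epsilon^{2-1/a}$. The exponent of the integrated time is therefore not the inverse of the observed decay exponent. The relation between the two that was tested in Ref.~\cite{AS} does not hold asymptotically along this line at $r=0$.

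Our power laws hold up to constant factors. We have not proved convergence to the MCT scaling functions, time-temperature superposition, or the corrections computed in Ref.~\cite{PMR}. The glass side of the transition and finite-dimensional lattices are also left for future work.

\appendix

\section{Estimate of the histories with several switches}
\label{appA}

We prove Eqs.~(\ref{upper}), (\ref{rough}) and (\ref{phior}). The dynamics is oriented throughout, so each subtree evolves autonomously and disjoint subtrees are independent.

\subsection{Cells and spells}

Fix $t$ and rescale time so that $(0,t)$ becomes $W=(0,R)$, with $R=h^{-3/2}\le t$. The clocks now ring at a rate of at least one, and all estimates will be uniform in this rate. We may suppose $R$ large, since otherwise Eqs.~(\ref{upper}) and (\ref{phior}) are trivial. We write $X\preceq Y$ for $X\le R^{o(1)}Y$.

The legal rings of a site cut $W$ into open intervals, its {\em cells}. Given its clock, its facilitation and the evolution of its descendants, its spin values on the cells are independent, each up with probability $p$. A site is {\em solid} if $W$ is a single up cell. An up cell of a site that is not solid is a {\em spell}. We write $e(I)$ for the right end of a spell $I$. The {\em deficiency} $d$ of a site is $m$ minus its number of solid children. A site with a spell has $d\ge1$. If $d=1$, every spell of a child lies inside a cell of the site.

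By stationarity and Eq.~(\ref{h}), for any interval $A\subset W$,
\begin{equation}
\mathbb P(A\text{ lies in a spell of a given site})=\chi(|A|)-\chi(R)\le|A|^{-\nu}.
\label{one}
\end{equation}
We shall often use the fact that an interval overlapping $A$ in length $|A|/j$ contains one of the $2j$ equal parts of $A$. For instance, the mean number of spells of length at least $\ell$ is at most $CR\ell^{-1-\nu}$. Also,
\begin{equation}
\mathbb P(\text{a spell of length}\ge\ell\text{ has an endpoint in a given subinterval of $W$ of length }u)\le Cu\,\ell^{-1-\nu}.
\label{end}
\end{equation}
Indeed, for $u\le\ell/2$ each kind of endpoint has probability at most $\chi(\ell/2)-\chi(\ell/2+u)\le u|\chi'(\ell/2)|$, and convexity gives $|\chi'(\ell/2)|\le C\ell^{-1-\nu}$. Longer intervals are subdivided.

\subsection{Covering a cell}

Let $N=\lceil\ln^2R\rceil$. Each site has the following two properties, except with probability $CR^2e^{-cN}$.

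(P1) If $d\ge1$, every interval inside a cell is the union of at most $N$ {\em gaps} of length at most one and at most $N$ {\em stretches}. Each stretch is an interval lying in spells of $d$ distinct children.

(P2) For every interval $L$ with $|L|\ge N$, the up cells that overlap $L$ in less than $|L|/N$ cover at most a fraction $(1+p)/2$ of $L$.

For (P1), condition on the cells of the children and reveal their spins in the order of time. Start a trial at time $s$. Let $s'\ge s$ be the first time at which fewer than $m$ of the children's up cells containing $s$ are still running. With probability at least $1-1/e$, the clock of the site rings in $(s',s'+1)$. At the first such ring, the children that have entered a new cell since $s$ have unrevealed spins. With probability at least $(1-p)^z$ these are all down, and then the ring is legal. If there is no legal ring in $(s',s'+1)$, start the next trial at $s'+1$.

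So $N-1$ trials in a row fail with probability at most $e^{-cN}$. Each trial contributes one stretch $(s,s')$ and one gap. A union bound over integer starting times proves (P1), with one further gap for rounding.

The same trials prove Eq.~(\ref{rough}). Start them at $0$, in the original time unit and with arbitrary $N$. Suppose that the root has $d\ge1$ and no legal ring. Then either $N$ trials fail, or some child has a spell containing one of the $4N$ equal parts of $(0,t)$.

For (P2), shrink $L$ to the largest subinterval $L'$ with integer endpoints, and consider the cells that overlap $L'$ in less than $2|L'|/N$. By Hoeffding's inequality, the up ones cover more than a fraction $p+(1-p)/4$ of $L'$ with probability at most $e^{-cN}$. A union bound over $L'$ proves (P2).

Now set
\begin{equation}
n=\lceil6\ln N/|\ln\theta|\rceil,\qquad \Lambda=N^{n+2}(2N)^n .
\end{equation}
Then $\theta^n\le N^{-6}$, while $\Lambda$ and $k^n$ are $R^{o(1)}$. Properties (P1) and (P2) hold at all sites down to depth $n$, except with probability $R^{-10}$. This is smaller than every bound below, so we assume them from now on.

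\subsection{Tracing a spell down the tree}

A spell of a site $y$ {\em lifts} to a spell $I$ of the root if every strict ancestor of $y$ has $d=1$ and has a spell containing it, the one at the root being $I$. Let $\mu=pF'(\chi(R))$, so that condition~(\ref{cond}) reads $p^{1/3}\mu\le\theta$. Suppose that an event $E_y$, determined by the subtree of $y$, singles out $j$ distinct spells of $y$. If $y$ has depth $i$, then
\begin{equation}
\mathbb P(E_y,\text{ and these spells lift to $j$ distinct spells})\le(p^{j-1}\mu/k)^i\;\mathbb P(E_y).
\label{lift}
\end{equation}
To see this, go up one generation at a time. The parent has $d=1$ when exactly $m-1$ of its other children are solid, which has probability $F'(\chi(R))/k$. The $j$ spells must then lie in $j$ distinct cells of the parent, and these are all up with probability $p^j$.

Let $L$ be an interval with $|L|\ge\Lambda$ inside a spell $I$ of the root. Call a site of depth $n$ {\em active} for $L$ if one of its spells overlaps $L$ in at least $|L|/\Lambda$. We claim:

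(T1) There is an active site, and the overlapping spell can be chosen to end no later than $I$.

(T2) If $y$ is the only active site, it has a spell that overlaps $L$ in at least $|L|/N$ and lifts to $I$.

Take an interval of length $\ell\ge2N$ inside a spell of a site $v$. By (P1) it contains a stretch of length at least $\ell/2N$, lying in spells of $d$ children. These cannot all continue through a legal ring of $v$, so one of them ends no later than the spell of $v$. Put $\rho=|L|/N^{n+2}$. By iteration, any subinterval of $L$ of length at least $\rho$, inside a spell of a site $v$ of depth at most $n$, yields an active site in the subtree of $v$. Taking $v$ to be the root proves (T1).

For (T2), apply (P1) to $L$ and discard the gaps and the stretches shorter than $\rho$. Any child with a spell containing a remaining stretch has an active site in its subtree. So the root has $d=1$, and all remaining stretches lie in spells of the child on the path to $y$. Repeat this for each remaining stretch, down to $y$. The total length discarded is at most
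\begin{equation}
2\rho\,(N+\dots+N^n)\le4|L|/N^2 ,
\end{equation}
so some stretch remains at every step. Thus all strict ancestors of $y$ have $d=1$, and the whole path is up on $L$ outside the discarded set. By (P2), $y$ has a spell overlapping $L$ in at least $|L|/N$. This spell meets the part of $L$ that was not discarded, so it lifts to $I$.

\subsection{Several spells at one site}

For $j=2,3$ and any intervals $A_i\subset W$,
\begin{equation}
\mathbb P(A_1,\dots,A_j\text{ lie in distinct spells of the root})\preceq\prod_i|A_i|^{-\nu}.
\label{multi}
\end{equation}
Let $Q_j$ be the supremum of the ratio of the two sides. It is finite, and $Q_1\le1$. We use induction on $j$. If some $|A_i|<\Lambda$, the ratio is at most $\Lambda^\nu Q_{j-1}$. Otherwise there are two cases.

Suppose that a single site $y$ is the only active site for all the $A_i$. By (T2) it has $j$ spells that lift to distinct spells, each containing one of the $2N$ equal parts of its $A_i$. By Eq.~(\ref{lift}), summed over $y$, this case contributes at most $(2N)^{j(1+\nu)}\theta^nQ_j\le Q_j/2$ to the ratio.

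In the remaining case, choose one spell for each $A_i$ by (T1). These spells are distinct, since they end within distinct spells of the root. If they all belong to one site, replace one of them by the spell of another active site. We then have $j$ distinct spells on at least two independent sites, each containing one of the $2\Lambda$ equal parts of its $A_i$. By induction this contributes $R^{o(1)}$. Hence $Q_j\le Q_j/2+R^{o(1)}$, which proves Eq.~(\ref{multi}).

We also need a version in which the second interval is placed relative to the end of the first spell. For intervals $A,B\subset W$,
\begin{equation}
\mathbb P\big(A\text{ lies in a spell $I$ of the root, and }e(I)+B\text{ in another}\big)\preceq w,\qquad w=R^\nu|A|^{-2\nu}|B|^{-\nu}.
\label{attached}
\end{equation}
Let $Q$ be the supremum of the ratio, again finite. Note that $w\ge|A|^{-2\nu}$ and $w\ge|A|^{-\nu}|B|^{-\nu}$. So Eq.~(\ref{one}) settles the cases $|A|<\Lambda$ and $|B|<2\Lambda$. It also shows that $A$ has two active sites with probability $\preceq w$.

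We may thus suppose that $A$ has only one active site $y$. By (T2), a spell $I^*$ of $y$ lifts to $I$ and contains one of the $2N$ equal parts $A^*$ of $A$. Put $M=p^{-n/2}=R^{o(1)}$. We define an interval $L=e(I^*)+B'$ inside a spell of the root as follows.

(i) If $e(I)-e(I^*)\le M|B|$, we can choose $B'$ from a fixed list of at most $4M$ intervals of length $|B|/2$ so that $L\subset e(I)+B$.

(ii) Otherwise we take $B'=(0,M|B|)$, and then $L\subset I$.

If a site other than $y$ is active for $L$, independence and Eq.~(\ref{one}) give a contribution $\preceq|A|^{-\nu}|B|^{-\nu}\le w$. If not, (T2) gives a second spell of $y$ containing $e(I^*)+B^*$, where $B^*$ is one of the $2N$ equal parts of $B'$. This is the event of Eq.~(\ref{attached}) at $y$, for $A^*$ and $B^*$. In case (i) the two spells lift to distinct spells, and we use Eq.~(\ref{lift}) with $j=2$. In case (ii) we use it with $j=1$, and gain from the greater length of $B^*$. The total contribution is at most
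\begin{equation}
CN^4\big[M(p\mu)^n+M^{-\nu}\mu^n\big]Qw\le CN^4\theta^nQw\le Qw/2 .
\end{equation}
Hence $Q\le Q/2+R^{o(1)}$, which proves Eq.~(\ref{attached}).

\subsection{Two spells that almost cover the window}

Let $\ell_1=R^{39/40}$ and $\ell_2=R^{9/10}$. Call a spell or a stretch {\em long} if its length is at least $\ell_2$. By Eqs.~(\ref{one}) and (\ref{multi}), among a bounded number of independent sites,
\begin{equation}
\mathbb P(\text{three long spells})\preceq(R/\ell_2)^3\ell_2^{-2}=R^{-3/2}.
\label{three}
\end{equation}
Say that two spells form a {\em $u$-pair} if each has length at least $\ell_1-u$ and together they leave uncovered a part of $W$ of length in $(0,u]$. We claim that, for $u\preceq\ell_2$,
\begin{equation}
\mathbb P(\text{there is a $u$-pair})\preceq R^{-27/20},
\label{pair}
\end{equation}
whether the spells belong to two independent sites or to one site.

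For two sites, one spell has an endpoint inside $W$ within distance $u$ of $0$, of $R$, or of an endpoint of the other spell. By Eq.~(\ref{end}), the probability is at most $Cu\ell_1^{-1-\nu}\cdot R\ell_1^{-1-\nu}\preceq R^{-27/20}$.

For one site, call the probability $P(u)$, and let $I,J$ be a $u$-pair of the root. By Eq.~(\ref{three}) we may suppose that the children have at most two long spells. Both $I$ and $J$ contain long stretches. If $d\ge2$, then $d=2$ and both long spells meet both $I$ and $J$. They would then forbid the legal ring between $I$ and $J$. So $d=1$, one long spell lies in $I$ and the other in $J$, and together they contain all the long stretches. They form a $u'$-pair with $u'=u+4N\ell_2$.

If they belong to different children, the previous estimate applies. If they belong to one child, they are its only $u'$-pair, and we use Eq.~(\ref{lift}) for one generation. Thus
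\begin{equation}
P(u)\le\theta P(u+4N\ell_2)+R^{-27/20+o(1)} .
\end{equation}
Iterating $N$ times proves Eq.~(\ref{pair}).

\subsection{Completion of the proof}

Consider at most $zk$ independent sites, and put $N'=2N^2$. Say that they {\em nearly cover} $W$ if $W$ is the union of at most $N'$ gaps of length at most one and at most $N'$ stretches, each lying in a spell of one of the sites.

We first bound the probability of a near cover in which a single spell $I$ leaves at most $\ell_1$ uncovered. By reversibility, suppose that the longer uncovered end is $(R-u,R)$. By Eq.~(\ref{end}), the case $u\le2N'$ has probability $\preceq R^{-5/3}$. Otherwise $\ell<u\le2\ell$ for some $\ell=2^iN'\le\ell_1$ with $i\ge1$. Then another spell $J$ overlaps $(R-u,R)$ in at least $\ell/2N'$. If $J$ belongs to a different site, Eqs.~(\ref{one}) and (\ref{end}) give a probability
\begin{equation}
\preceq(\ell/R)\,R^{-\nu}\ell^{-\nu}.
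\label{scale}
\end{equation}

If $J$ belongs to the same site, it contains $e(I)+B$ for one of the $8N'$ equal parts $B$ of $(0,2\ell)$. For fixed $B$, consider the event that an up cell $I$ contains $(R/4,R-2\ell)$, that $e(I)\in[R-2\ell,R-\ell)$, and that $e(I)+B$ lies in another up cell. Translate this event backwards in time by $0,\ell,2\ell,\dots$, up to $R/4$. The translates have equal probability. They are disjoint, because they prescribe different ranges for the end of the cell containing $R/2$. Each implies the event of Eq.~(\ref{attached}) with $A=(R/4,R/2)$. So Eq.~(\ref{scale}) holds in this case too. Summing over $\ell$ gives $\preceq R^{-5/3}\ell_1^{1/3}=R^{-161/120}$.

In any other near cover, the long spells cover all of $W$ except a length at most $u=2N'\ell_2$, while each leaves more than $\ell_1$ uncovered. If there are fewer than three of them, there are exactly two, and they either cover $W$ or form a $u$-pair. We now use Eqs.~(\ref{three}) and (\ref{pair}). Outside an event of probability
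\begin{equation}
R^{-161/120+o(1)}=h^{2+1/80-o(1)}\le Ch^{2+\kappa},
\label{except}
\end{equation}
{\em a near cover has exactly two long spells, which belong to different sites and cover $W$, and each of which leaves more than $\ell_1$ uncovered}. For a given ordered pair of sites, an initial and a final spell overlap with probability $S[\chi]\le Ch^2$. In particular, a near cover has total probability $O(h^2)$.

To prove Eq.~(\ref{upper}), recall that $\chi/p$ is the probability that the root has no legal ring. The case $d\le0$ contributes $F(\chi)$. If $d\ge1$, the children nearly cover $W$ by (P1). Outside the event of Eq.~(\ref{except}) we must have $d=1$, since otherwise both long spells would contain every long stretch. So exactly $m-1$ children are solid, and two others have an initial and a final spell that overlap. This has probability at most $K(\chi)S[\chi]$, and Eq.~(\ref{upper}) follows.

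To prove Eq.~(\ref{phior}), note that the proof of (P1) also applies to the center and its neighbors, with deficiencies computed from their own thresholds. Suppose that the center has no legal ring. If it is up, then either at least $m+1$ neighbors are solid, or the neighbors nearly cover $W$. If it is down, there are three possibilities. The center may have $d\ge1$, or some solid neighbor may have $d\ge1$. In these two cases the second neighbors nearly cover $W$, by two applications or one application of (P1). Otherwise at least $m+1$ neighbors start up and have $d\le0$, which each does independently with probability $p\langle B_{k,m+1}(\chi)\rangle$. Adding these contributions gives $\Phi(\chi)+O(h^2)$.

\section{Spectral gap for uniform facilitation}

The persistence is a mixture of exponentials with rates at least $\min(p,1-p)/\Trel$. By Eqs.~(\ref{resD}) and (\ref{resC}), $\phi(2t)\ge c\,\phi(t)$ at some $t\asymp\tau$. Hence $\Trel\ge c\tau$.

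For the converse, let $T_n$ be the inverse gap of the oriented tree of depth $n$ with unconstrained leaves. Orienting the lattice towards a point at infinity lowers the Dirichlet form, so $\Trel\le\sup_nT_n$.

Let $H$ be minus the generator of $k$ independent trees of depth $n$. Let $\Pi$ be the indicator that fewer than $m$ of their roots are up. On the tree of depth $n+1$, minus the generator acts as $H$ on functions that do not depend on the root spin. It acts as $H+\Pi$ on functions with zero mean in that spin. The latter operator describes the process killed at a legal ring, a standard tool for oriented models (see, e.g., Ref.~\cite{Chleboun}). Thus $1/T_{n+1}=\min(1/T_n,E)$, where $E$ is the lowest eigenvalue of $H+\Pi$.

Suppose that $T_{n+1}>T_n$, so that $E=1/T_{n+1}$. Let $\Psi$ be a normalized eigenfunction, and let $w=(\Psi,1)^2$. The quadratic form of $\Psi$ on the infinite tree is at most $E$. The Cauchy--Schwarz inequality therefore gives
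\begin{equation}
\frac{w}{s+E}\le\frac1p\int_0^\infty e^{-st}\chi(t)\,dt,\qquad s\ge0 .
\label{overlap}
\end{equation}
Write $\Psi=\sum_j\Psi_j$ (the Hoeffding decomposition), where $\Psi_j$ is a sum of terms that have zero mean in $j$ of the $k$ trees and are constant in the others. Then $\|\Psi_0\|^2=w$ and
\begin{equation}
\sum_jj\|\Psi_j\|^2\le ET_n<1,\qquad(\Psi,\Pi\Psi)\le E .
\label{modes}
\end{equation}

{\em Discontinuous case, $f<k$.} Equation~(\ref{modes}) gives $\sum_{j\ge2}\|\Psi_j\|^2\le w$, so $\|\Psi-\Psi_1\|^2\le2w$. Since $m\ge2$, we have $\Pi=1$ whenever $k-1$ of the roots are down. Taking the variance in the tree that contributes most to $\Psi_1$, we get $(\Psi_1,\Pi\Psi_1)\ge(1-p)^{k-1}\|\Psi_1\|^2/k$. Thus $c\|\Psi_1\|\le\sqrt E+\sqrt{2w}$, while $\|\Psi_1\|^2\ge1-2w$. This forces $E+w\ge c$. Equation~(\ref{overlap}) at $s=0$ gives $w\le C\tau E$. Hence $T_{n+1}\le C\tau$ whenever $T_{n+1}>T_n$, which proves Eq.~(\ref{resG}) in this case.

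{\em Continuous case, $f=k$.} Equation~(\ref{modes}) gives $1-w\le ET_n$. We use Eq.~(\ref{overlap}) at $s=E$, together with $\chi\le Ct^{-a}$, to find
\begin{equation}
T_{n+1}-T_n\le w/E\le CT_{n+1}^{1-a}.
\end{equation}
Summing over $n$ gives $T_n\le Cn^{1/a}$ for $n\ge1$, uniformly in $\epsilon$.

To remove the dependence on the depth we use two inequalities of Cancrini {\it et al.} Let $p_\ell$ be the probability that an up path joins the root to depth $\ell$. For a function $g$ on a finite oriented tree, let $\bar g_v$ be its average over the strict descendants of $v$. Let $\mathcal V$ be the sum over $v$ of the mean variance of $\bar g_v$ in the spin at $v$; it satisfies ${\rm Var}\,g\le\mathcal V$. Define $\mathcal V_\ell$ in the same way, with $g$ multiplied in the term $v$ by the indicator that no up path joins a child of $v$ to depth $\ell$ below $v$. For $\ell$ a power of two, the first two steps in Sec.~2.1 of Ref.~\cite{CMRT} give
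\begin{equation}
\mathcal V\le2\mathcal V_\ell+2(\ell+1)\frac{p_\ell}p\,\mathcal V,\qquad
\mathcal V_\ell\le C\Big(\sum_{2^i\le\ell}\sqrt{T_{2^i}}\Big)^2\mathcal D(g),
\label{CM}
\end{equation}
where $\mathcal D$ is the Dirichlet form. These steps are presented there at $p=1/k$. They use this only through the bound $p_j\le2/[(k-1)j]$, which is proved there for all $p\le1/k$.

That bound and $p_{j+1}\le(1-k\epsilon)p_j$ allow us to choose $\ell\asymp1/\epsilon$ with $(\ell+1)p_\ell\le p/4$. Equation~(\ref{CM}) then gives $\sup_nT_n\le C\ell^{1/a}\le C\tau$, which completes the proof of Eq.~(\ref{resG}).

\end{document}
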